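\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sumflat}{\sideset{}{^\flat}\sum}
\newcommand{\sumcl}{\sideset{}{'}\sum}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Correlations of $3$-torsion]{On the $3$-torsion in class groups of quadratic fields with shifted discriminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

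\begin{abstract}
Let $h_3(D)$ be the size of the $3$-torsion in the class group of the quadratic field of discriminant $D$. We show that for almost all shifts $l$ the mean of $h_3(D)h_3(D+l)$ is the square of the Davenport--Heilbronn mean, with power savings in the error term and in the number of exceptions. For almost all $l$, at least a quarter of the pairs of imaginary quadratic fields whose discriminants differ by $l$ have both class numbers prime to $3$. We also count the representations of a large integer as a sum of four discriminants of cubic fields. These results follow from a version of the Davenport--Heilbronn theorem twisted by an arbitrary additive character, which we prove with the best possible exponent.
\end{abstract}

\maketitle

\section{Introduction}

Once the mean of an arithmetic function is known, one may ask whether its values at $n$ and $n+l$ are correlated. We consider this question for torsion in class groups, where the heuristics of Cohen and Lenstra \cite{CL} suggest that different fields should behave independently.

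For a quadratic field of discriminant $D$, let $h(D)$ be the class number and let $h_3(D)$ be the number of ideal classes whose cube is trivial. Fix a sign $\pm$ for the whole paper. Davenport and Heilbronn \cite{DH} proved that the mean of $h_3(D)$ over fundamental discriminants with $0<\pm D\leq X$ tends to
\[
\kappa=\begin{cases}4/3&\text{for the sign $+$,}\\ 2&\text{for the sign $-$.}\end{cases}
\]
Our subject is the comparison of
\[
C(X,l)=\sumflat_{n\leq X}h_3(\pm n)\,h_3(\pm(n+l))\qquad\text{with}\qquad F(X,l)=\sumflat_{n\leq X}1,
\]
where $\flat$ means that $\pm n$ and $\pm(n+l)$ are both discriminants of quadratic fields. The sums are empty if $l\equiv2\pmod 4$. For all other $l\leq X$ we have $F(X,l)\gg X$, and independence predicts that $C(X,l)\sim\kappa^2F(X,l)$. We prove this for almost all shifts.

\begin{theorem}\label{thm:corr}
For all $\ve>0$ we have
\[
\sum_{1\leq l\leq X}\left|C(X,l)-\kappa^2F(X,l)\right|^2\ll X^{\frac{53}{18}+\ve}.
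\]
In particular, for any $\delta>0$, the formula
\[
C(X,l)=\kappa^2F(X,l)+O(X^{1-\delta})
\]
holds for all but $O(X^{\frac{17}{18}+2\delta+\ve})$ of the shifts $1\leq l\leq X$.
\end{theorem}

\begin{remark}\label{rem:xi}
The exponent that we obtain is $\frac83+\xi$, for any $\xi\geq0$ such that
\begin{equation}\label{eq:second}
\sum_{0<\pm D\leq X}h_3(D)^2\ll X^{1+\xi+\ve}.
\end{equation}
Heath-Brown and Pierce \cite[Corollary 1.4]{HBP} proved \eqref{eq:second} with $\xi=\frac5{18}$, for both signs. It is reported in \cite[Remark 7.1]{TK} that Pagano has announced $\xi=0$ for imaginary fields. This would replace $\frac{17}{18}$ by $\frac23$, but none of our theorems relies on it. Our method does not evaluate $C(X,l)$ for any individual $l$.
\end{remark}

The first moment of $h_3(D)$ has received much attention. Nakagawa and Horie \cite{NH} computed it in arithmetic progressions, and Belabas, Bhargava and Pomerance \cite{BBP} obtained a power saving. Bhargava, Shankar and Tsimerman \cite{BST} and Taniguchi and Thorne \cite{TT} found a secondary term of order $X^{5/6}$, and the error term was reduced to $O(X^{2/3+\ve})$ in \cite{BTT}. We know of no earlier asymptotic formula for $C(X,l)$, even for almost all $l$.

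Chattopadhyay and Saikia \cite{CS} asked about pairs of fields $\Q(\sqrt D)$, $\Q(\sqrt{D+l})$ whose class numbers are both indivisible by a given prime. They obtained a positive proportion of such pairs for real fields and the prime $3$. The mean value $\kappa$ shows that $3\nmid h(D)$ for at least $\frac56$ of real fields and at least $\frac12$ of imaginary fields. For pairs, inclusion--exclusion leaves a proportion $\frac23$ in the real case, and no positive proportion in the imaginary case. For almost all shifts we can multiply the proportions instead.

\begin{theorem}\label{thm:indiv}
Let $\delta,\ve>0$. For all but $O(X^{\frac23+2\delta+\ve})$ of the shifts $1\leq l\leq X$ we have
\[
\sumflat_{\substack{n\leq X\\ 3\nmid h(\pm n)h(\pm(n+l))}}1\ \geq\ \Big(\frac{3-\kappa}{2}\Big)^2F(X,l)-X^{1-\delta}.
\]
The constant is $\frac14$ for imaginary fields and $\frac{25}{36}$ for real fields.
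\end{theorem}

\subsection{Sums of discriminants of cubic fields}
By class field theory, the number of cubic fields with a given fundamental discriminant $D$ is $(h_3(D)-1)/2$. Let $R_s(n)$ be the number of $s$-tuples of cubic fields, up to isomorphism, whose discriminants are fundamental, have sign $\pm$, and add up to $\pm n$. Let $R_s^0(n)$ be the corresponding number for quadratic fields.

\begin{theorem}\label{thm:sums}
Fix $s\geq4$. For large $n$ we have $R^0_s(n)\gg n^{s-1}$ and
\[
R_s(n)=\Big(\frac{\kappa-1}{2}\Big)^sR_s^0(n)+O\big(n^{s-1-\frac1{18}+\ve}\big).
\]
\end{theorem}

The proof also gives an asymptotic formula for $s=3$, provided that \eqref{eq:second} holds with some $\xi<\frac16$.

All three theorems are deduced from the following estimate.

\begin{theorem}\label{thm:exp}
For all $\ve>0$, uniformly in $\alpha\in\R$, we have
\[
\sum_{0<\pm D\leq X}\big(h_3(D)-\kappa\big)e(\alpha D)\ll X^{\frac56+\ve},
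\]
where $D$ runs over discriminants of quadratic fields.
\end{theorem}

The exponent cannot be lowered, since at $\alpha=0$ the sum is asymptotic to a non-zero multiple of $X^{5/6}$ \cite[Theorem 1.2]{TT}. Results in progressions, such as those of \cite{TT}, apply only when $\alpha$ is close to a rational number of small denominator.

To prove Theorem \ref{thm:exp} we count binary cubic forms. We use Bhargava's averaging method as presented in \cite{BST}, with smooth weights as in \cite{SST}, and a variant of the discriminant-reducing identity of \cite{BST}. The new ingredient is a Weyl estimate for the discriminant of a binary cubic form. It saves the power $\frac34$ of the length of the variables, and it is uniform both in the shape of the box and in the congruence conditions imposed by the sieve. The discriminant is quadratic in the last coefficient $d$ and cubic in the preceding coefficient $c$. One differencing in $(c,d)$ therefore produces a geometric series times a quadratic Weyl sum, and we use the other two coefficients to show that both are usually small.

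\subsection*{Notation}
We write $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\Z$. The parameter $X$ is large. The value of $\ve$ may change from line to line. Implied constants may depend on $\ve$, on $s$ and on the fixed weight functions. A condition such as $|n|\ll M$ in a sum means $|n|\leq CM$ for a suitable constant $C$.

\section{The main proposition}

We identify the binary cubic form $f=ax^3+bx^2y+cxy^2+dy^3$ with $(a,b,c,d)$. Its discriminant
\[
\Disc f=b^2c^2-4ac^3-4b^3d-27a^2d^2+18abcd
\]
is invariant under the action $(g\cdot f)(x,y)=f((x,y)g)$ of $\SL_2$. For a prime $p$, let $\sigma_p(f)$ be the number of simple roots of $f$ in $\mathbf{P}^1(\mathbf{F}_p)$, which is $0$ if $p\mid f$. Let $\tau_p(f)=1$ if $f$ is congruent modulo $p$ to a scalar multiple, possibly zero, of the cube of a linear form, and let $\tau_p(f)=0$ otherwise. Extend $\sigma$ and $\tau$ multiplicatively to square-free indices.

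Suppose that $km$ is square-free, that $km\leq P\leq X$, and that $t\geq\frac12$. Let $w$ be a smooth function supported in a fixed compact subset of $\R^4$, with fixed bounds for its derivatives. Define
\[
T(\theta)=\sum_{\substack{f\in\Z^4\\ a\neq0}}\sigma_k(f)\tau_m(f)\,
w\Big(\frac{at^3}{P},\frac{bt}{P},\frac{c}{Pt},\frac{d}{Pt^3}\Big)e(\theta\Disc f).
\]
For $\rho\in\Q$ let $\fS_{k,m}(\rho)$ be the mean value of the periodic function $\sigma_k(f)\tau_m(f)e(\rho\Disc f)$ on $\Z^4$. The means of $\sigma_p$ and $\tau_p$ are $1-p^{-2}$ and $p^{-2}$, so
\begin{equation}\label{eq:Striv}
|\fS_{k,m}(\rho)|\leq m^{-2}.
\end{equation}
We measure rational approximation by the function
\[
K(\theta;Z)=\min_{q\geq1}\big(q+Z\|q\theta\|\big).
\]

\begin{proposition}\label{prop}
Put
\[
N=\frac{P}{kmt^3},\qquad Y=\frac{P^4}{m^2},\qquad K=K(\theta km^2;Y/k).
\]
\begin{enumerate}
\item[(i)] We have $T(\theta)\ll X^\ve Y$.
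\item[(ii)] Suppose that $\theta=\rho+\beta$, and that $q$ is a positive integer with $qkm^2\rho\in\Z$ and $q(1+P^4|\beta|)\leq NX^{-\ve}$. Then
\[
T(\theta)=P^4\fS_{k,m}(\rho)\int_{\R^4}w(f)e(\beta P^4\Disc f)\,df+O(X^\ve Y/N).
\]
\item[(iii)] We have $T(\theta)\ll X^\ve Ym^{\frac14}\min(N,K)^{-\frac34}$.
\end{enumerate}
\end{proposition}

\subsection{Rational approximation}
Given $\theta$ and $Z$, we call $q+Z|q\theta-r|$ the \emph{height} of a reduced fraction $r/q$. Thus $K(\theta;Z)$ is the least height of a fraction.

\begin{lemma}\label{lem:K}
\begin{enumerate}
\item[(a)] We have $K(\theta;Z)\leq2Z^{1/2}$ for $Z\geq1$. For $Z,Z'>0$ and integers $n\geq1$,
\begin{gather*}
K(\theta;Z')\geq\min(1,Z'/Z)K(\theta;Z),\\
K(\theta;Z)/n\leq K(n\theta;Z/n)\leq K(\theta;Z).
\end{gather*}
\item[(b)] The heights of two distinct fractions have product at least $Z$. If $\theta=r/q+\beta$ with $(r,q)=1$, and $n$ is a non-zero integer, then
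\[
\frac1{K(n\theta;Z)}\leq\frac{(n,q)}{q(1+Z|n\beta|)}+\frac qZ+q|n\beta|.
\]
\item[(c)] If $1\ll M_1,M_2\ll X^{O(1)}$ and $\gamma\in\R$, then
\begin{multline*}
\sum_{|n|\ll M_1}\min(M_2,\|\theta n+\gamma\|^{-1})\\
\ll X^\ve M_1M_2\Big(\frac1{K(\theta;M_1M_2)}+\frac1{M_1}+\frac1{M_2}\Big).
\end{multline*}
\item[(d)] If $1\ll A,Z\ll X^{O(1)}$, then
\[
\frac1A\sum_{0<|a|\ll A}\frac1{K(a\theta;Z)}\ll X^\ve\Big(\frac1{K(\theta;AZ)}+Z^{-\frac12}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound in (a) is Dirichlet's theorem, and the others follow from the definition. If distinct fractions $r_i/q_i$ have heights $H_i$, then
\[
1\leq q_1|q_2\theta-r_2|+q_2|q_1\theta-r_1|\leq H_1H_2/Z.
\]
So if some fraction has height $H$, the least height is at least $\min(H,Z/H)$. Applying this to $n\theta$ and $nr/q$ gives (b).

In (c) and (d) we may assume that the parameters are at least $1$. For (c), put $Z=M_1M_2$ and $H=K(\theta;Z)$. Dirichlet's theorem gives a reduced fraction $r/q$ with $q\leq2Z/H$ and $|q\theta-r|\leq H/(2Z)$. The minimality of $H$ forces $q\geq H/2$. Now use the standard bound $O((1+M_1/q)(M_2+q\log2q))$ for the sum.

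For (d), let $1\leq H\ll Z^{1/2}$. If $K(a\theta;Z)\leq H$, then $a$ divides some $n$ with $0<n\ll AH$ and $\|n\theta\|\leq H/Z$. If such an $n$ exists, then $K(\theta;AZ)\ll AH$. Hence (c), with $M_1=AH$ and $M_2=Z/H$, shows that the number of these $n$ is
\[
\ll X^\ve AH\big(K(\theta;AZ)^{-1}+Z^{-1/2}\big).
\]
Each has $O(X^\ve)$ divisors, and we sum over dyadic values of $H$.
\end{proof}

\subsection{Analysis of the local weights}

\begin{lemma}\label{lem:local}
Fix $a,b\in\Z$, and write $m=m_0m_1$ with $m_0=(a,m)$.
\begin{enumerate}
\item[(a)] The set of $(c,d)$ with $\tau_m(a,b,c,d)=1$ is empty unless $m_0\mid b$. It is a disjoint union of at most three sets of the form $c\equiv c_0\pmod m$, $d\equiv d_0\pmod{m_1}$.
\item[(b)] For fixed $c_0,d_0$ there is an expansion
\[
\sigma_k(a,b,c_0+mc,d_0+m_1d)=\sum_{u,v,j\bmod k}\gamma(u,v,j)\,\one_{d+uc\equiv v\ (k)}\,e(jc/k),
\]
in which $\sum_{v,j}|\gamma(u,v,j)|\ll k^\ve$ for each $u$.
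\end{enumerate}
\end{lemma}

\begin{proof}
If $p\nmid3a$, then $\tau_p=1$ determines $c$ and $d$ modulo $p$. If $p\mid3a$, it says that $p\mid b$ and $p\mid c$. This proves (a).

For (b) it suffices to treat a prime $k=p$, with $3$ in place of $k^\ve$. The point $(x:1)$ is a root when $d+uc\equiv v_u$, where $u=m_0x$. It is simple when in addition $c\not\equiv c_u$. Here $v_u$ and $c_u$ do not depend on $c$ or $d$. Expand $1-\one_{c\equiv c_u}$ in additive characters. The point $(1:0)$ contributes a constant $\iota\in\{0,1\}$, which we write as $\iota p^{-1}\sum_{u,v}\one_{d+uc\equiv v}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop}(i) and (ii)}
Since $P\geq km$, Lemma \ref{lem:local} shows that for fixed $a,b$ we have
\begin{equation}\label{eq:cdtriv}
\sum_{|c|\ll Pt}\ \sum_{|d|\ll Pt^3}\sigma_k(f)\tau_m(f)\ll X^\ve\frac{P^2t^4(a,m)}{m^2}.
\end{equation}
The sum $T(\theta)$ is empty unless $t^3\ll P$. In that case we sum \eqref{eq:cdtriv} over $0<|a|\ll P/t^3$ and $|b|\ll P/t$ to obtain (i).

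In (ii) we have $N\geq1$. Terms with $a=0$ have $m\mid b$, so by \eqref{eq:cdtriv} they may be added at a cost of $O(X^\ve P^3t^3/m^2)=O(X^\ve Y/N)$.

If $\tau_p(f)=1$, then $f$ is $\SL_2(\Z)$-equivalent to a form with $p\mid a,b,c$. Every monomial of $\Disc$ has degree at least two in $a,b,c$. Hence $\tau_m(f)=1$ implies $\nabla\Disc(f)\equiv0\pmod m$, and then
\[
\Disc(f+qkmf')\equiv\Disc f\pmod{qkm^2}\qquad(f'\in\Z^4).
\]
Therefore $\sigma_k(f)\tau_m(f)e(\rho\Disc f)$ has period $qkm$, and we apply Poisson summation to this modulus. The derivatives of order $j$ of $w(f)e(\beta P^4\Disc f)$ are $O_j((1+P^4|\beta|)^j)$. Every side of the box has length
\[
\gg P/t^3\geq X^\ve qkm(1+P^4|\beta|).
\]
By repeated integration by parts, the non-zero frequencies contribute $O(1)$. The zero frequency gives the stated main term. \qed

\subsection{Estimates for the Weyl sum I}
We turn to (iii). Put $M=\min(N,K)$. By (i) we may assume that $M\geq1$. By Fourier inversion we may replace $w$ by the indicator function of a fixed box times an arbitrary linear phase.

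Split the sum according to $m_0=(a,m)$, and apply Lemma \ref{lem:local}. We rename the variables, writing
\[
f=(m_0a,\ b,\ c_0+mc,\ d_0+m_1d).
\]
The new variables $a,b,c,d$ lie in intervals whose lengths are bounded by constant multiples of
\[
L_a=\frac{P}{t^3m_0},\qquad L_b=\frac Pt,\qquad L_c=\frac{Pt}{m},\qquad L_d=\frac{Pt^3}{m_1}.
\]
Set
\[
\lambda=mm_0,\quad\psi=\theta m^2,\quad\vartheta=k\psi,\quad L=\frac{L_d}k,\quad Z=\frac{Y}{kL_a}.
\]
Then $K=K(\vartheta;Y/k)$, and we have
\begin{equation}\label{eq:rel}
\begin{gathered}
\lambda L_aL_c^3=L_a^2L_d^2=L_aL_bL_cL_d=Y,\qquad Z=L_bL_cL\gg M^3,\\
kM\ll L_a\ll L_b/m_0,\qquad kM\ll L_c\ll L_d.
\end{gathered}
\end{equation}
For some $m_0\mid m$ we get
\begin{equation}\label{eq:Ta}
T(\theta)\ll X^\ve\sum_{0<|a|\ll L_a}T_a,\qquad T_a=\sum_{\substack{|b|\ll L_b\\ m_0\mid b}}\ \sum_{u\bmod k}|U(a,b,u)|,
\end{equation}
where
\begin{multline*}
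U(a,b,u)=\sum_{\substack{(c,d)\in I_1\times I_2\\ d+uc\equiv v\ (k)}}
e\big(\psi(-4\lambda ac^3+18abcd-27a^2d^2)\\ +\mu_2c^2+\mu_1c+\mu_0d\big).
\end{multline*}
The intervals $I_1,I_2$, the residue $v$ and the real numbers $\mu_i$ may depend on $a,b,u$.

Fix $a$, and put $\varphi=18\vartheta a$ and
\[
K_0=K(\varphi;Z),\qquad K_1=K(54\vartheta ka^2;L^2),\qquad K_2=K(24\psi\lambda a;L_c^3).
\]
For $h\neq0$ define
\begin{align*}
G(h)&=\frac1{L_c}\sup_{I,\mu}\Big|\sum_{c\in I}e(-12\psi\lambda ahc^2+\mu c)\Big|,\\
E(h)&=\frac1{L_bL_dL}\sum_{|b|\ll L_b}\ \sum_{u\bmod k}\ \sum_{\substack{|h'|\ll L_d\\ k\mid h'+uh}}\min\big(L,\|\varphi(bh-3ah')\|^{-1}\big).
\end{align*}
The supremum is over real $\mu$ and intervals $I$ of length $O(L_c)$, so $G(h)\ll1$. We write $\langle\,\cdot\,\rangle$ for the average $L_c^{-1}\sum_{0<|h|\ll L_c}$.

\begin{lemma}\label{lem:diff}
We have $T_a^2\ll X^\ve m_0^{-1}(L_bL_cL_d)^2\,\Xi(a)$, where
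\[
\Xi(a)=\langle GE\rangle+M^{-1}K_0^{-1}+M^{-2}.
\]
\end{lemma}

\begin{proof}
Cauchy's inequality gives $T_a^2\ll kL_bm_0^{-1}\sum_{b,u}|U|^2$. Differencing in $(c,d)$, we get
\[
|U|^2\leq\sum_{\substack{|h|\ll L_c,\ |h'|\ll L_d\\ k\mid h'+uh}}
\Big|\sum_{\substack{(c,d)\in I_1'\times I_2'\\ d+uc\equiv v\ (k)}}e(-12\psi\lambda ahc^2+\mu c+\eta d)\Big|,
\]
where $\eta=18\psi a(bh-3ah')$, the $I_i'$ are subintervals of the $I_i$, and $\mu$ is independent of $c$ and $d$.

Suppose that $h\neq0$. On detecting the congruence with additive characters, we find that the inner sum is
\[
\ll\frac{L_cG(h)}k\sum_{j\bmod k}\min(L_d,\|\eta+j/k\|^{-1})\ll X^\ve L_cG(h)\min(L,\|k\eta\|^{-1}).
\]
Here $k\eta=\varphi(bh-3ah')$. After dropping the condition $m_0\mid b$, these terms give $\langle GE\rangle$.

Suppose that $h=0$. Then $h'=kh''$ with $|h''|\ll L$, and $\mu=\varphi bh''$. There are $O(L_d)$ choices for $d$ together with the class of $c$ modulo $k$. The remaining sum over $c$ is $O(\min(L_c/k,\|k\varphi bh''\|^{-1}))$. By the divisor bound and Lemma \ref{lem:K}(a) and (c),
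\[
\sum_{b,h''}\min\Big(\frac{L_c}k,\|k\varphi bh''\|^{-1}\Big)\ll X^\ve\frac Zk\Big(\frac k{K_0}+\frac1M\Big),
\]
where the term $1/M$ also covers $bh''=0$. So the contribution of $h=0$ to $\Xi(a)$ is $O(L_c^{-1}(kK_0^{-1}+M^{-1}))$. This suffices, since $L_c\gg kM$.
\end{proof}

\subsection{Estimates for the Weyl sum II}

\begin{lemma}\label{lem:GE}
We have
\[
\langle G^2\rangle\ll X^\ve(K_2^{-1}+L_c^{-1})\ll X^\ve\lambda(K_0^{-1}+M^{-1}).
\]
Moreover $E(h)\ll X^\ve(E_0(h)+M^{-1})$, where
\[
0\leq E_0(h)\leq K_1^{-1},\qquad\langle E_0\rangle\ll X^\ve K_0^{-1}.
\]
\end{lemma}

\begin{proof}
Differencing gives
\[
G(h)^2\ll L_c^{-2}\sum_{|j|\ll L_c}\min(L_c,\|24\psi\lambda ahj\|^{-1}).
\]
The first bound follows from the divisor bound and Lemma \ref{lem:K}(c). Since $\lambda L_c^3=kZ$, Lemma \ref{lem:K}(a) gives $K_2\gg K(\psi a;kZ)/\lambda\gg K_0/\lambda$, which proves the second.

We estimate $E(h)$ in two ways. For fixed $b$ and $u$, the variable $h'$ runs over a progression of difference $k$ with $O(L)$ terms. Lemma \ref{lem:K}(c) therefore gives
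\begin{equation}\label{eq:E1}
E(h)\ll X^\ve(K_1^{-1}+M^{-1}).
\end{equation}

Next put $\delta_1=(h,k)$, $\delta=(h,3ak)=(h,3a\delta_1)$ and $R=L_b|h|+|a|L_d$. The sum over $u$ gives the weight $\delta_1$ to those $h'$ that are divisible by $\delta_1$, and the weight $0$ to the rest. Hence $n=bh-3ah'$ is a multiple of $\delta$, and $|n|\ll R$. For a given $n$, the solutions $(b,h')$ lie in a progression of difference $(3a\delta_1/\delta,\ h\delta_1/\delta)$. Since $\delta_1\leq\delta$, $|a|\ll L_b$ and $|h|\ll L_d$, the total weight of $n$ is
\[
\ll\delta\min\Big(\frac{L_b}{|a|},\frac{L_d}{|h|}\Big)\ll\frac{\delta L_bL_d}R.
\]
We have $R/\delta\geq L/3\gg M$, so Lemma \ref{lem:K}(c) yields
\[
E(h)\ll\frac{\delta}{RL}\sum_{|n'|\ll R/\delta}\min(L,\|\varphi\delta n'\|^{-1})\ll X^\ve\Big(\frac1{K(\varphi\delta;RL/\delta)}+\frac1M\Big).
\]
Now $RL\geq Z|h|/L_c$ by \eqref{eq:rel}. It follows from Lemma \ref{lem:K}(a) that
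\begin{equation}\label{eq:E2}
E(h)\ll X^\ve\Big(\frac{(h,3ak)L_c}{|h|K_0}+\frac1M\Big).
\end{equation}
Let $E_0(h)$ be the smaller of the first terms inside the brackets in \eqref{eq:E1} and \eqref{eq:E2}. The bound for $\langle E_0\rangle$ holds because $\sum_{0<|h|\ll L_c}(h,3ak)/|h|\ll X^\ve$.
\end{proof}

\subsection{Proof of Proposition \ref{prop}(iii)}
Write $\mathbf{E}_a$ for $L_a^{-1}\sum_{0<|a|\ll L_a}$. We have $\lambda^{1/4}m_0^{-1/2}\leq m^{1/4}$. So by \eqref{eq:Ta} and Lemma \ref{lem:diff} it is enough to show that
\[
\mathbf{E}_a\,\Xi(a)^{\frac12}\ll X^\ve\lambda^{\frac14}M^{-\frac34}.
\]
By Lemma \ref{lem:K}(d) and \eqref{eq:rel},
\begin{equation}\label{eq:K0av}
\mathbf{E}_a\,K_0^{-1}\ll X^\ve(K^{-1}+M^{-\frac32})\ll X^\ve M^{-1}.
\end{equation}
Lemma \ref{lem:GE} gives
\[
X^{-\ve}\Xi(a)\ll\langle GE_0\rangle+M^{-1}\lambda^{\frac12}(K_0^{-1}+M^{-1})^{\frac12}.
\]
The second term is acceptable, by \eqref{eq:K0av} and H\"older's inequality. It remains to prove that
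\begin{equation}\label{eq:goal}
\mathbf{E}_a\,\langle GE_0\rangle^{\frac12}\ll X^\ve\lambda^{\frac14}M^{-\frac34}.
\end{equation}

\subsubsection{The case $K\geq M^{3/2}$}
Here \eqref{eq:goal} follows from $\langle GE_0\rangle\ll\langle E_0\rangle\ll X^\ve K_0^{-1}$ and the first bound in \eqref{eq:K0av}.

\subsubsection{The case $M\leq K<M^{3/2}$}
By Cauchy's inequality and Lemma \ref{lem:GE},
\begin{equation}\label{eq:CS}
\langle GE_0\rangle^2\leq\langle E_0^2\rangle\langle G^2\rangle\ll X^\ve K_0^{-1}K_1^{-1}(K_2^{-1}+L_c^{-1}).
\end{equation}
Write $\vartheta=r/q+\beta$, with $(r,q)=1$ and $K=q(1+|\beta|Y/k)$. Then $q\leq K$ and $q|\beta|\leq kK/Y$. Put
\[
k_0=(k,q),\qquad z=z(a)=(a,qk)L_a/|a|\gg1.
\]
We apply Lemma \ref{lem:K}(b) with $n=18a$ and with $n=54ka^2$. Using \eqref{eq:rel}, we get
\[
\frac1{K_0}\ll\frac zK+\frac KZ\ll\frac zK,\qquad
\frac1{K_1}\ll\frac{k_0z^2}K+\frac K{L^2}\ll\frac{k_0z^2K}{M^2}.
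\]
Next, $\psi=r/(qk)+\beta/k$. The reduced denominator of $r/(qk)$ divides $qk$ and is a multiple of $qk_0$. Lemma \ref{lem:K}(b) with $n=24\lambda a$ therefore gives
\[
\frac1{K_2}+\frac1{L_c}\ll\frac{\lambda z}{k_0K}+\frac{kK}{L_c^3}+\frac1{L_c}\ll\frac{\lambda z}{k_0M},
\]
since $L_c\gg kM$. Thus the right side of \eqref{eq:CS} is $O(X^\ve\lambda z^4M^{-3})$. Finally,
\[
\mathbf{E}_a\,z(a)=\sum_{0<|a|\ll L_a}\frac{(a,qk)}{|a|}\ll X^\ve.
\]
This proves \eqref{eq:goal}, and the proposition follows. \qed

\section{Proof of the main theorems}

We first prove Theorem \ref{thm:exp}. Fix a smooth function $\omega\geq0$, supported in $\pm[\frac12,2]$, such that $\sum_{j\in\Z}\omega(y/2^j)=1$ for $\pm y>0$. Define
\begin{align*}
S(\alpha)&=\sum_D(h_3(D)-1)\,\omega(D/X)\,e(\alpha D),\\
S_0(\alpha)&=\sum_D\omega(D/X)\,e(\alpha D),
\end{align*}
where $D$ runs over discriminants of quadratic fields. It suffices to prove that
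\begin{equation}\label{eq:smooth}
S(\alpha)=(\kappa-1)S_0(\alpha)+O(X^{\frac56+\ve})
\end{equation}
uniformly in $\alpha$. Indeed, the sum in the theorem splits into $O(\log X)$ dyadic pieces. In each piece we detect $|D|\leq X$ by $\int_0^1e(\gamma D)\sum_{|n|\leq X}e(-\gamma n)\,d\gamma$, which costs a factor $O(\log X)$.

From now on we write $\alpha=\rho+\beta$, where $\rho$ is a fraction of least height for the pair $(\alpha,X)$.

\subsection{Reduction to a counting problem}
We write $\sum'_f$ for a sum over the $\SL_2(\Z)$-classes of irreducible integral binary cubic forms, each weighted by the reciprocal of the order of its stabiliser. We quote two facts.

The first is the Delone--Faddeev correspondence \cite[\S2]{BST}, which holds over $\Z$ and over $\Z_p$. Under the action $g\cdot f=(\det g)^{-1}f((x,y)g)$, the $\GL_2$-orbits of forms are in bijection with cubic rings. Discriminants are preserved, and stabilisers correspond to automorphism groups. An order with fundamental discriminant $D$ in a cubic field is maximal and has no non-trivial automorphisms. There are $(h_3(D)-1)/2$ such orders \cite[\S8.1]{BST}, and so
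\begin{equation}\label{eq:h3}
h_3(D)-1=\sumcl_{\Disc f=D}1.
\end{equation}

The second is the following uniformity estimate, for square-free $n$ (see \cite[\S3]{TT} and \cite[\S4]{BTT}, which build on \cite{BBP}):
\begin{equation}\label{eq:tail}
\sumcl_{\substack{0<|\Disc f|\leq X\\ n^2\mid\Disc f}}1\ll Xn^{-2+\ve}.
\end{equation}

For odd $p$ let $\cD_p=\Z_p\setminus p^2\Z_p$. Let $\cD_2\subset\Z_2$ consist of the classes $1\bmod4$ and $8,12\bmod16$. An integer $D\neq1$ is the discriminant of a quadratic field exactly when it lies in every $\cD_p$. Let $\nu_p(f)=1$ if $f$ is $\SL_2(\Z)$-equivalent to a form with $p^2\mid a$, $p\mid b$, $p\nmid c$, and let $\nu_p(f)=0$ otherwise. We extend $\nu$ multiplicatively.

\begin{lemma}\label{lem:fund}
On $\Z_p^4$, the indicator function of the condition $\Disc f\notin\cD_p$ is $\tau_p+\nu_p$. This condition implies that $p^2\mid\Disc f$.
\end{lemma}

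\begin{proof}
We always have $\Disc f\equiv(bc+ad)^2\pmod4$. This proves the second statement, and the first when $p\nmid\Disc f$. Otherwise we may assume that $p\mid a$ and $p\mid b$, and then $\tau_p(f)=1$ exactly when $p\mid c$. For odd $p$ we have $\Disc f\equiv-4ac^3\pmod{p^2}$. For $p=2$, writing $a=2a'$ and $b=2b'$, we have
\[
\tfrac14\Disc f\equiv(b'c+a'd)^2-2a'c^3\pmod4.
\]
In both cases $\Disc f\notin\cD_p$ exactly when $p\mid c$ or $p^2\mid a$.
\end{proof}

\begin{lemma}\label{lem:sieve}
We have
\[
S(\alpha)=\sum_{km\leq X^{1/6}}\mu(km)S_{k,m}+O(X^{\frac56+\ve}),
\]
where
\[
S_{k,m}=\sumcl_f\sigma_k(f)\tau_m(f)\,\omega\Big(\frac{k^2\Disc f}X\Big)e(\alpha k^2\Disc f).
\]
\end{lemma}

\begin{proof}
Insert \eqref{eq:h3}, and detect fundamental discriminants by
\[
\prod_p(1-\nu_p-\tau_p)=\sum_{k,m}\mu(km)\nu_k\tau_m.
\]
By \eqref{eq:tail}, the terms with $km>X^{1/6}$ contribute $O(X^{5/6+\ve})$.

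For the other terms, consider the sets
\[
\mathcal A_k=\{f:k^2\mid a,\ k\mid b,\ (c,k)=1\},\qquad\mathcal B_k=\{f:k\mid d,\ (c,k)=1\}.
\]
Let $\Gamma^0(k)$ and $\Gamma_0(k)$ be the subgroups of $\SL_2(\Z)$ in which $k$ divides the upper right entry and the lower left entry, respectively. The group $\SL_2(\Z)$ is transitive on $\mathbf P^1(\Z/k\Z)$, and a form with $\nu_k=1$ has a unique double root modulo each $p\mid k$. So the classes with $\nu_k=1$ correspond to the $\Gamma^0(k)$-orbits on $\mathcal A_k$, with the same stabilisers. Likewise, the $\Gamma_0(k)$-orbits on $\mathcal B_k$ correspond to classes of forms with a chosen simple root modulo each $p\mid k$. A weighted count of these orbits is therefore a sum $\sum'_f\sigma_k(f)(\cdots)$.

The map $f\mapsto k^{-2}f(x,ky)$, that is,
\begin{equation}\label{eq:switch}
(a,b,c,d)\mapsto(a/k^2,\ b/k,\ c,\ kd),
\end{equation}
is a bijection from $\mathcal A_k$ to $\mathcal B_k$ which intertwines the two actions. It divides the discriminant by $k^2$, and it preserves irreducibility and $\tau_m$. The lemma follows.
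\end{proof}

The group $\SL_2(\R)$ acts transitively, with finite stabilisers, on the real forms of discriminant $\pm1$. Choose a smooth compactly supported function $W_0$ on this set with $\int W_0(g^{-1}\cdot f)\,dg=1$. Put
\[
W(f)=\omega(\Disc f)\,W_0(|\Disc f|^{-1/4}f).
\]
Then $W\in C_c^\infty(\R^4)$ and $\int W(g^{-1}\cdot f)\,dg=\omega(\Disc f)$.

There is a fundamental domain $\cF$ for $\SL_2(\Z)\backslash\SL_2(\R)$ consisting of elements
\[
g=\begin{pmatrix}1&0\\u&1\end{pmatrix}\begin{pmatrix}t^{-1}&0\\0&t\end{pmatrix}g_1,\qquad|u|\leq\tfrac12,\quad t\geq\tfrac12,\quad g_1\in\mathrm{SO}_2,
\]
and $dg=t^{-3}\,du\,dt\,dg_1$ (see \cite[\S5]{BST}). Put $P=X^{1/4}k^{-1/2}$, so that $km\leq P$ whenever $km\leq X^{1/6}$. Unfolding gives
\[
S_{k,m}=\int_{\cF}\ \sum_{\substack{f\in\Z^4\\ \text{irreducible}}}\sigma_k(f)\tau_m(f)\,W\Big(\frac{g^{-1}\cdot f}P\Big)e(\alpha k^2\Disc f)\,dg.
\]

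Irreducible forms have $a\neq0$. Let $T_{k,m}(g)$ be the inner sum with irreducibility replaced by the condition $a\neq0$. We can write $g=\operatorname{diag}(t^{-1},t)g_0$, with $g_0$ in a fixed compact set. Hence $T_{k,m}(g)$ is the sum $T(\alpha k^2)$ of Section 2, with $w(f)=W(g_0^{-1}\cdot f)$.

This sum is empty unless $t^3\ll P$, and it involves $O(X^\ve P^3)$ reducible forms. Indeed, $O(P^3)$ forms have $d=0$. If $ad\neq0$, then $a$ and $d$ leave $O(X^\ve)$ choices for a primitive linear factor, and this factor and $b$ determine $c$. Furthermore $\sigma_k(f)\ll X^\ve$, and each form occurs for $O(X^\ve)$ values of $m$, because $m$ divides the non-zero integer $\Disc f$. Since $\sum_kP^3\ll X^{3/4}$, we conclude that
\begin{equation}\label{eq:unfold}
S(\alpha)=\sum_{km\leq X^{1/6}}\mu(km)\int_\cF T_{k,m}(g)\,dg+O(X^{\frac56+\ve}).
\end{equation}

\subsection{Applying the main proposition}
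Define
\[
J(\beta)=\int_{\R^4}W(f)e(\beta X\Disc f)\,df,\qquad I(\beta)=\int_\R\omega(y)e(\beta Xy)\,dy.
\]
Write $f=|y|^{1/4}g\cdot f_0$, with $\Disc f_0=\pm1$. By invariance and homogeneity, $df$ is a constant multiple of $dy\,dg$. Hence
\begin{equation}\label{eq:J}
J(\beta)=c_\infty I(\beta)\ll(1+X|\beta|)^{-1}
\end{equation}
for a constant $c_\infty$. The parameters in Proposition \ref{prop} are now
\[
N=\frac{X^{1/4}}{k^{3/2}mt^3},\qquad Y=\frac X{(km)^2},\qquad K=K\Big(\alpha k^3m^2;\frac X{k^3m^2}\Big).
\]

\begin{lemma}\label{lem:apply}
For square-free $km\leq X^{1/6}$ and $g\in\cF$ we have
\[
T_{k,m}(g)=\frac X{k^2}\fS_{k,m}(k^2\rho)J(\beta)+O\big(X^\ve Y\min(1,m^{\frac14}N^{-\frac34})\big).
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop}(i) and \eqref{eq:Striv}, both $T_{k,m}(g)$ and the main term are $O(X^\ve Y)$. So we may assume that $N\geq1$.

Suppose that $K\leq NX^{-\ve}$. Then $\alpha=\rho'+\beta'$, where $qk^3m^2\rho'\in\Z$ and $q(1+X|\beta'|)=K$ for some $q$. The height of $\rho'$ for the pair $(\alpha,X)$ is at most
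\[
k^3m^2K\ll X^{\frac14-\ve}k^{\frac32}m\leq X^{\frac12-\ve}.
\]
The height of $\rho$ is no larger, so $\rho'=\rho$ by Lemma \ref{lem:K}(b). The claim now follows from Proposition \ref{prop}(ii).

Suppose that $K>NX^{-\ve}$. By Proposition \ref{prop}(iii), $T_{k,m}(g)$ is bounded by the error term. We must show that the main term is too. Let $q_1\leq2X^{1/2}$ be the denominator of $k^3m^2\rho$, so that $K\leq q_1(1+X|\beta|)$.

Apply parts (ii) and (iii) of the proposition to an auxiliary sum, in which $P=X$, $t=1$, $\theta=k^2\rho$ and $\int w=1$. For this sum the parameter $N$ is at least $X^{5/6}$. The parameter $K$ equals $q_1$, by Lemma \ref{lem:K}(b). Comparing the two results gives
\[
\fS_{k,m}(k^2\rho)\ll X^\ve m^{-\frac74}q_1^{-\frac34}.
\]
By \eqref{eq:J}, the main term in the lemma is therefore $O(X^\ve Ym^{1/4}K^{-3/4})$, as required.
\end{proof}

\subsubsection{The error terms}
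We have
\[
\min(1,m^{\frac14}N^{-\frac34})\leq m^{\frac29}N^{-\frac23}\leq X^{-\frac16}kmt^2.
\]
We use this for $t\leq X$, and the bound $1$ for $t>X$. The errors in Lemma \ref{lem:apply} then contribute
\[
\ll X^{\frac56+\ve}\sum_{km\leq X^{1/6}}\frac1{km}\int_{1/2}^X\frac{dt}t\ll X^{\frac56+\ve}
\]
to \eqref{eq:unfold}. By \eqref{eq:Striv}, the sum of the main terms can be extended to all $k,m$ with an error of the same size. Thus
\begin{equation}\label{eq:Smain}
S(\alpha)=c_\infty\operatorname{vol}(\cF)XI(\beta)\sum_{k,m}\frac{\mu(km)}{k^2}\fS_{k,m}(k^2\rho)+O(X^{\frac56+\ve}).
\end{equation}

\subsubsection{The singular series}
Factor the character $n\mapsto e(\rho n)$ as $\prod_p\chi_p(n)$, where $\chi_p$ is an additive character of $\Z_p$, trivial for almost all $p$. Define
\[
\fS(\rho)=\prod_p\int_{\cD_p}\chi_p(y)\,dy.
\]

\begin{lemma}\label{lem:series}
The sum over $k,m$ in \eqref{eq:Smain} equals $c_1\fS(\rho)$, where $c_1$ does not depend on $\rho$.
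\end{lemma}

\begin{proof}
For a $p$-adic unit $v$, the map $f\mapsto v^{-1}f(x,vy)$ multiplies $\Disc f$ by $v^2$, and preserves $\sigma_p$, $\tau_p$ and the measure on $\Z_p^4$. Hence the sum is an Euler product, with factors
\[
\int_{\Z_p^4}(1-\tau_p(f))\chi_p(\Disc f)\,df-p^{-2}\int_{\Z_p^4}\sigma_p(f)\chi_p(p^2\Disc f)\,df.
\]
The functions $\nu_p$ and $\sigma_p$ are sums of the indicator functions of $p+1$ translates under $\SL_2(\Z)$ of the closures of $\mathcal A_p$ and $\mathcal B_p$, respectively. The map \eqref{eq:switch} with $k=p$ multiplies $p$-adic measure by $p^2$. So the subtracted term equals $\int\nu_p(f)\chi_p(\Disc f)\,df$. By Lemma \ref{lem:fund}, the Euler factor is
\[
\int_{\Disc f\in\cD_p}\chi_p(\Disc f)\,df.
\]
It remains to show that the image of $df$ under $\Disc$ has constant density on $\cD_p$.

The Jacobian of $g\mapsto g\cdot f$ at the identity of $\GL_2$ is a constant multiple of $\Disc f$. So the $\GL_2(\Z_p)$-orbit attached to a cubic ring $\mathcal O$ of discriminant $D$ has measure proportional to $|D|_p/\#\Aut\mathcal O$. Under $\Disc$, this measure is spread uniformly over $D\Z_p^{\times2}$, a set of measure proportional to $|D|_p$. The density at $D$ is therefore proportional to $\sum_{\mathcal O}1/\#\Aut\mathcal O$, summed over rings with discriminant in $D\Z_p^{\times2}$.

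For $D\in\cD_p$ these rings are maximal, and by Lemma \ref{lem:fund} they are not totally ramified. If $D$ is a square, they are $\Z_p^3$ and the unramified cubic ring, and the sum is $\frac16+\frac13=\frac12$. Otherwise the only one is the product of $\Z_p$ with the ring of integers of $\Q_p(\sqrt D)$, and the sum is again $\frac12$.
\end{proof}

\subsubsection{The leading constant}
We claim that
\begin{equation}\label{eq:S0}
S_0(\alpha)=X\fS(\rho)I(\beta)+O(X^{\frac56}).
\end{equation}
For odd $n$, let $u_n(D)$ be the indicator function of the conditions $D\in\cD_2$ and $n^2\mid D$. Fundamental discriminants are detected by $\sum_{n\text{ odd}}\mu(n)u_n(D)$, and the terms $n>X^{1/6}$ contribute $O(X^{5/6})$ to $S_0(\alpha)$. For smaller $n$, Poisson summation gives
\[
\sum_{D\in\Z}u_n(D)\omega(D/X)e(\alpha D)=X\sum_{\rho'\in\Q}\widehat u_n(\rho')I(\alpha-\rho').
\]
Here $\widehat u_n(\rho')$ is the mean of $u_n(D)e(\rho'D)$. It is $O(n^{-2})$, and it vanishes unless $16n^2\rho'\in\Z$.

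By Lemma \ref{lem:K}(b), every $\rho'\neq\rho$ has height at least $X^{1/2}$. Those that occur in the sum thus satisfy $X|\alpha-\rho'|\gg X^{1/6}$, and they are negligible by the rapid decay of $I$. Finally, the sum of $\mu(n)\widehat u_n(\rho)$ over odd $n\leq X^{1/6}$ is $\fS(\rho)+O(X^{-1/6})$. This proves \eqref{eq:S0}.

Combining \eqref{eq:Smain}, Lemma \ref{lem:series} and \eqref{eq:S0}, we get
\[
S(\alpha)=\kappa'S_0(\alpha)+O(X^{\frac56+\ve}),
\]
with $\kappa'$ independent of $\alpha$ and $X$. Take $\alpha=0$ and let $X\to\infty$. The theorem of Davenport and Heilbronn shows that $\kappa'=\kappa-1$. This establishes \eqref{eq:smooth}, and hence Theorem \ref{thm:exp}. \qed

\subsection{Proof of Theorems \ref{thm:corr} and \ref{thm:indiv}}
For $n\geq1$, let $\phi(n)=1$ if $\pm n$ is the discriminant of a quadratic field, and let $\phi(n)=0$ otherwise. Put
\[
H(n)=\phi(n)h_3(\pm n),\qquad\Delta(n)=H(n)-\kappa\phi(n).
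\]
By Parseval's identity and Theorem \ref{thm:exp}, every finitely supported sequence $v$ satisfies
\begin{equation}\label{eq:pars}
\sum_{l\in\Z}\Big|\sum_{n\leq X'}\Delta(n)v(n+l)\Big|^2\ll X^{\frac53+\ve}\sum_n|v(n)|^2\qquad(X'\leq2X).
\end{equation}
For $1\leq l\leq X$ we have
\[
C(X,l)-\kappa^2F(X,l)=\sum_{n\leq X}\Delta(n)H(n+l)+\kappa\sum_{n\leq X}\phi(n)\Delta(n+l).
\]
Apply \eqref{eq:pars} to the first sum, with $X'=X$ and $v=H\one_{[1,2X]}$. Apply it to the second with $X'=2X$, $v=\phi\one_{[1,X]}$ and $-l$ in place of $l$. By \eqref{eq:second} the total is $O(X^{8/3+\xi+\ve})$. Theorem \ref{thm:corr} follows on taking $\xi=\frac5{18}$.

Next let $\chi(n)$ be the indicator function of $H(n)=1$, and put $\varpi=(3-\kappa)/2$. Since $h_3$ is a power of $3$, we have
\[
\chi\geq\tfrac12(3\phi-H)=\varpi\phi-\tfrac12\Delta.
\]
We use this twice, each time against a non-negative factor, to get
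\begin{multline*}
\sum_{n\leq X}\chi(n)\chi(n+l)\geq\varpi^2F(X,l)\\
-\frac12\sum_{n\leq X}\Delta(n)\chi(n+l)-\frac\varpi2\sum_{n\leq X}\phi(n)\Delta(n+l).
\end{multline*}
By \eqref{eq:pars}, each of the last two sums exceeds $X^{1-\delta}$ in size for only $O(X^{2/3+2\delta+\ve})$ shifts $l\leq X$. This proves Theorem \ref{thm:indiv}.

We also justify the lower bound for $F(X,l)$ stated in the introduction. If $l\not\equiv2\pmod4$, there is a class $n\bmod16$ on which $\pm n$ and $\pm(n+l)$ lie in $\cD_2$. Remove from it those $n$ for which $n$ or $n+l$ is divisible by the square of an odd prime. Since $\sum_{p>2}p^{-2}<\frac14$, we obtain $F(X,l)\geq X/32+O(X^{1/2})$. \qed

\subsection{Proof of Theorem \ref{thm:sums}}
Let $s\geq3$, and put
\[
\widehat\phi(\alpha)=\sum_{j\leq n}\phi(j)e(\alpha j),\qquad\widehat\Delta(\alpha)=\sum_{j\leq n}\Delta(j)e(\alpha j).
\]
Then
\[
R_s(n)=2^{-s}\int_0^1\big((\kappa-1)\widehat\phi(\alpha)+\widehat\Delta(\alpha)\big)^se(-\alpha n)\,d\alpha.
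\]
The term free of $\widehat\Delta$ is the main term of the theorem. By Theorem \ref{thm:exp}, Parseval's identity and \eqref{eq:second}, the other terms are
\[
\ll\int_0^1\big(|\widehat\Delta||\widehat\phi|^{s-1}+|\widehat\Delta|^s\big)\,d\alpha\ll n^{s-1+\ve}\big(n^{-\frac16}+n^{\xi-\frac{s-2}6}\big).
\]
For $s\geq4$ and $\xi=\frac5{18}$ this gives the stated error term. For $s=3$ it saves a power of $n$ whenever $\xi<\frac16$.

Finally, every class modulo $16$ is a sum of three classes contained in $\cD_2$. Fix such classes for $\pm n$, and remove the triples in which some summand is divisible by the square of an odd prime. Since $3\sum_{p>2}p^{-2}<\frac34$, this leaves $R_3^0(n)\gg n^2$. Choosing the other $s-3$ summands freely below $n/(2s)$ gives $R_s^0(n)\gg n^{s-1}$. \qed

\begin{thebibliography}{99}

\bibitem{BBP} K. Belabas, M. Bhargava and C. Pomerance, \emph{Error estimates for the Davenport--Heilbronn theorems}, Duke Math. J. 153 (2010), 173--210.

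\bibitem{BST} M. Bhargava, A. Shankar and J. Tsimerman, \emph{On the Davenport--Heilbronn theorems and second order terms}, Invent. Math. 193 (2013), 439--499.

\bibitem{BTT} M. Bhargava, T. Taniguchi and F. Thorne, \emph{Improved error estimates for the Davenport--Heilbronn theorems}, Math. Ann. 389 (2024), 3471--3512.

\bibitem{CS} J. Chattopadhyay and A. Saikia, \emph{Simultaneous indivisibility of class numbers of pairs of real quadratic fields}, arXiv:2012.01202.

\bibitem{CL} H. Cohen and H. W. Lenstra, Jr., \emph{Heuristics on class groups of number fields}, Lecture Notes in Math. 1068, Springer, 1984, 33--62.

\bibitem{DH} H. Davenport and H. Heilbronn, \emph{On the density of discriminants of cubic fields. II}, Proc. Roy. Soc. London Ser. A 322 (1971), 405--420.

\bibitem{HBP} D. R. Heath-Brown and L. B. Pierce, \emph{Averages and moments associated to class numbers of imaginary quadratic fields}, Compos. Math. 153 (2017), 2287--2309.

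\bibitem{NH} J. Nakagawa and K. Horie, \emph{Elliptic curves with no rational points}, Proc. Amer. Math. Soc. 104 (1988), 20--24.

\bibitem{SST} A. Shankar, A. S\"odergren and N. Templier, \emph{Central values of zeta functions of non-Galois cubic fields}, Invent. Math. 243 (2026), 33--116.

\bibitem{TT} T. Taniguchi and F. Thorne, \emph{Secondary terms in counting functions for cubic fields}, Duke Math. J. 162 (2013), 2451--2508.

\bibitem{TK} \emph{Real quadratic fields whose tame kernel has order divisible by a given prime}, preprint, arXiv:2612.43747.

\end{thebibliography}

\end{document}
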